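\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\tb}{\mathrm{tb}}

\begin{document}

\title[A non-regular Lagrangian disk]{Branched covers, rational convexity, and a non-regular Lagrangian disk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The main theorem of a recent preprint of Breen, Roy, and Wang states that every Lagrangian disk with Legendrian boundary in a $4$-dimensional Weinstein domain is a cocore, up to Weinstein deformation equivalence. We show that this statement is false. We construct a Lagrangian disk that is not a cocore of any Weinstein structure on the ambient smooth manifold. The same construction gives a non-regular Lagrangian sphere, and a symplectic disk whose exterior is not Stein. The statement does hold in the standard $4$-ball, which is the case needed for its applications to knots, and we give a short proof of that case.
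\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

A Lagrangian in a Weinstein domain can be studied with handle diagrams when it is compatible with a handle decomposition of the domain. Eliashberg, Ganatra, and Lazarev \cite{EGL} called such Lagrangians regular, and asked how restrictive the condition is. This article concerns the first interesting case, that of disks in dimension four.

\subsection{Regularity of Lagrangian disks}
A Lagrangian $L$ in a Weinstein domain is \emph{regular} if some Weinstein homotopy, during which $L$ stays Lagrangian, makes the Liouville field tangent to $L$. The basic example is the cocore of a critical handle.

\begin{question}[{cf.\ \cite[Problem 2.5]{EGL}}]\label{q:regular}
Is every exact Lagrangian with Legendrian boundary in a Weinstein domain regular?
\end{question}

If a concave end is allowed, the answer is no: there are the caps of Lin \cite{Lin} and the concordances of Dimitroglou Rizell and Golovko \cite{DRG}. For domains, Breen, Roy, and Wang \cite[Theorem 1]{BRW} announced the following positive answer. Two Weinstein structures are \emph{deformation equivalent} if they become Weinstein homotopic after one of them is pulled back by a diffeomorphism.
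\begin{itemize}
\item[$(*)$] \emph{In any Weinstein $4$-manifold $W$ with convex boundary, each Lagrangian disk with Legendrian boundary is a cocore of some Weinstein structure on $W$ in the given deformation equivalence class.}
\end{itemize}
No proof of $(*)$ at this level of generality is possible, because it has a counterexample.

\begin{mainthm}[A non-regular Lagrangian disk]\label{thm:counter}
There exist a connected $4$-dimensional Weinstein domain $W$ and a properly embedded Lagrangian disk $L\subset W$ with Legendrian boundary such that
\[
\pi_1(\partial W\setminus\partial L)\longrightarrow\pi_1(W\setminus L)
\]
is not surjective. No Weinstein structure on the smooth manifold $W$ has Liouville field tangent to $L$. In particular, $L$ is not a cocore of any Weinstein structure on $W$, whatever its symplectic form or deformation class.
\end{mainthm}

\noindent Thus Question \ref{q:regular} has a negative answer. Two variations come at little extra cost.

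\begin{corollary}\label{cor:variants}
Each of the following exists in some $4$-dimensional Weinstein domain:
\begin{enumerate}
\item a Lagrangian sphere that is not regular;
\item a properly embedded symplectic disk with transverse boundary whose exterior admits no structure of a Stein domain.
\end{enumerate}
\end{corollary}

\noindent Part (2) answers \cite[Question 1.1]{BRW} in the negative; see also the discussion in \cite[\S1]{ACRZ}.

\begin{remark}
The argument for $(*)$ passes through \cite[Proposition 6.6]{BRW}, which isotopes a symplectic pushoff of $L$ to a positive multisection of a Lefschetz fibration. This cannot be done for our disk, since the exterior of a multisection is built from handles of index at most $2$. We believe that the error lies in the index computation of \cite[Lemma 6.5]{BRW}. There the Conley--Zehnder index is taken in the page framing of a binding component, while the relative Chern number is taken in the contact framing of $\partial L$. If the first framing is $k$ less than the second, the index is $-2k$ rather than $0$, and automatic transversality fails for $k\geq1$. Our proofs do not depend on this diagnosis, or on any result of \cite{BRW}.
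\end{remark}

\subsection{Disks in the four-ball}
The applications of $(*)$ to Lagrangian slice knots and to contact surgery in \cite{BRW,BZ} involve only the standard ball. There the statement is true.

\begin{mainthm}[Lagrangian disks in the ball are cocores]\label{thm:ball}
Let $L$ be a Lagrangian disk in the standard $B^4$ with Legendrian boundary $\Lambda$. Then $L$ is a cocore of a Weinstein structure on $B^4$ that is deformation equivalent to the standard one. The contact structure $\xi'$ induced on the boundary satisfies $(S^3,\xi',\Lambda)\cong(S^3,\xi_{\st},\Lambda)$. Moreover, contact $(+1)$-surgery on $\Lambda$ is Stein fillable.
\end{mainthm}

The proof takes about a page and uses no nearly Lefschetz fibrations. It replaces $L$ by a complex curve, using Boileau--Orevkov \cite{BO} and Rudolph \cite{Ru}, and attaches one handle to the Stein exterior of that curve. The link between disk exteriors and positive contact surgery is due to Conway--Etnyre--Tosun \cite{CET}. Mark--Tosun \cite{MT} combined it with \cite{BO} in the symplectic category, and our proof is a Stein version of their argument.

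\subsection{Branched covers and rational convexity}
We outline the proof of Theorem \ref{thm:counter}. As in \cite{DRG}, the obstruction to regularity is a failure of ribbonness. We detect it with a Fox $3$-coloring that is constant on the boundary but not in the interior.

It is easy to find a Lagrangian $N\subset B^4$ with such a coloring if $N$ need not be exact or orientable. We imitate the ribbon presentation of the spun trefoil, using Lagrangian surgery \cite{Po} to make the tube. The key observation is that the coloring survives in branched covers, while the topology of $N$ can be destroyed there. Duval and Sibony \cite{DS} proved that Lagrangians are rationally convex, and this lets us prescribe how the branch curves link and meet $N$. A first double cover orients $N$. A second, branched along a curve that cuts $N$ into polygons, replaces $N$ by the doubles of these polygons. These are planar surfaces, and Weinstein handles turn them into one disk. The orientation is what allows the coloring to extend over the handles.

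The doubling of surfaces with boundary on a branch curve is a familiar device in real algebraic geometry; for Lagrangians it appears in \cite{ADK}.

\subsection*{Organization}
The obstruction is set up in \S\ref{sec:color}, and the surface $N$ is built in \S\ref{sec:knot}. The branched cover is constructed in \S\ref{sec:cover}. We prove Theorem \ref{thm:counter} and Corollary \ref{cor:variants} in \S\ref{sec:proof}. Theorem \ref{thm:ball} is proved in \S\ref{sec:ball}, which is independent of the rest.

\section{Colorings and regularity}\label{sec:color}

Surfaces in a compact $4$-manifold are smooth, compact, and properly embedded. They may be empty, disconnected, or non-orientable. We write $\nu(S)$ for a tubular neighborhood of $S$.

\begin{definition}\label{def:color}
Let $S$ be a surface in a compact $4$-manifold $W$. A \textbf{coloring} of $(W,S)$ is a three-sheeted covering $E\to W\setminus S$ whose monodromy around each meridian of $S$ is a transposition. It is \textbf{essential} if
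\begin{itemize}
\item[(C1)] $E$ has a section over $\partial W\setminus\partial S$, and
\item[(C2)] some loop in $W\setminus S$ has monodromy of order three.
\end{itemize}
\end{definition}

A transposition fixes exactly one sheet. Hence a coloring has at most one section over any connected set that contains a meridian. Over $\nu(S)\setminus S$ it has exactly one, the \textbf{canonical section}, given by the fixed sheet over each punctured normal disk.

\begin{lemma}\label{lem:obstruction}
If $(W,S)$ has an essential coloring, then no Weinstein structure on $W$ has Liouville field tangent to $S$.
\end{lemma}

\begin{proof}
Suppose there is one. Its skeleton is a finite union of stable manifolds. These are isotropic, hence of dimension at most $2$, so we can perturb the loop in (C2) off the skeleton. The Liouville flow then carries each point of the loop to $\partial W$, in a time that depends continuously on the point. Flow lines that start off $S$ stay off $S$. So the loop is freely homotopic in $W\setminus S$ to a loop in $\partial W\setminus\partial S$. By (C1) its monodromy fixes a sheet, a contradiction.
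\end{proof}

For any surface $S$ in a $4$-ball $V$, the Thom isomorphism gives $H_1(V\setminus S;\Z/2)\cong H_0(S;\Z/2)$. Hence there is a double cover of $V\setminus S$ that is nontrivial on every meridian, the one defined by the mod $2$ linking number. Adding a trivial sheet gives the \textbf{standard coloring} of $(V,S)$.

\begin{lemma}\label{lem:glue}
Let $S$ be a surface in a $4$-ball $V$. Let $F\subset\partial V$ be a codimension-zero submanifold such that $F\setminus S$ is connected and $H_1(F\setminus S)$ is generated by meridians of $S$. Suppose a three-sheeted covering of $F\setminus S$ has a section and sends meridians to transpositions. Then it is isomorphic to the restriction of the standard coloring.
\end{lemma}

\begin{proof}
Removing the section leaves a double cover, which is determined by its monodromy on generators of $H_1(F\setminus S)$.
\end{proof}

\section{A knotted Lagrangian in the ball}\label{sec:knot}

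For a function $\phi$ on a complex manifold we write $\lambda_\phi=-d\phi\circ J$. Let $\phi_0=|z|^2$ on $\C^2$, so that $B^4=\{\phi_0\le1\}$ and $d\lambda_{\phi_0}$ is a multiple of the standard symplectic form.

\begin{proposition}\label{prop:knot}
There is a closed Lagrangian surface $M_0\subset\C^2$ that agrees with $\R^2$ in the shell $\{\frac12\le\phi_0\le2\}$, such that $N_0=M_0\cap B^4$ is connected, is not a disk, and $(B^4,N_0)$ has an essential coloring.
\end{proposition}

\begin{proof}
Let $\beta\subset\C$ be a simple closed curve that meets the disk of radius $2$ exactly in $[-2,2]$. The Lagrangian torus $T_0=\beta\times\beta$ meets $B^4$ in the real disk $D$. Put $B'=\{\phi_0<\frac12\}$. Let $T$ be a product of two small circles, contained in a ball $B''\subset B'\setminus D$. By van Kampen's theorem,
\[
\pi_1\big(B^4\setminus(D\cup T)\big)=\pi_1(B^4\setminus D)*\pi_1(B''\setminus T).
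\]
Using mod $2$ linking numbers, map the first factor onto $\langle(12)\rangle\subset S_3$ and the second onto $\langle(23)\rangle$. This defines a coloring $E$ of $(B^4,D\cup T)$, whose monodromy group over $B'$ is all of $S_3$. Fix a loop $\ell\subset B'$ with monodromy of order three.

Since $E$ is connected over $B'$, some path in $E$ over $B'$ joins the canonical section near $D$ to the canonical section near $T$. By general position, its projection extends to an embedded arc from $D$ to $T$ that misses $\ell$ and has interior disjoint from $D\cup T$. Let $V\subset B'\setminus\ell$ be a thin ball around this arc, meeting each of $D$ and $T$ in one standard disk. The group $\pi_1(V\setminus(D\cup T))$ is generated by two meridians, and both fix the sheet given by the path. So $E$ has a section over $V\setminus(D\cup T)$.

Apply to $T_0$ a Hamiltonian diffeomorphism supported in the interior of $V$, chosen so that the image meets $T$ transversely and at least once. Remove each intersection point by Lagrangian surgery \cite{Po}, which replaces two small disks through the point by an annulus in an arbitrarily small neighborhood. The result is a closed embedded Lagrangian $M_0$ that agrees with $T_0\cup T$ outside $V$ and near $\partial V$. The surface $N_0$ is obtained by joining a disk to a torus with at least one tube, so it is connected and is not a disk.

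By Lemma \ref{lem:glue} with $F=\partial V$, the part of $E$ outside $V$ glues to the standard coloring of $(V,N_0\cap V)$. The loop $\ell$ gives (C2). The boundary of $N_0$ is an unknot, whose group is generated by a meridian, and this gives (C1).
\end{proof}

\section{A Stein branched cover}\label{sec:cover}

\subsection{Rational convexity}
A compact set in $\C^2$ is \textbf{rationally convex} if every point outside it lies on an algebraic curve disjoint from it. We use two classical results.

\begin{theorem}\label{thm:DS}
\leavevmode
\begin{enumerate}
\item \emph{(Duval--Sibony \cite[Theorem 3.1]{DS})} If $\phi$ is a smooth strictly plurisubharmonic function on $\C^2$, every closed surface that is Lagrangian for $d\lambda_\phi$ is rationally convex.
\item \emph{(Oka--Weil; see \cite{St})} A function holomorphic near a rationally convex compact set $A$ is a uniform limit on $A$ of quotients $p/q$ of polynomials, where $q$ has no zeros on $A$.
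\end{enumerate}
\end{theorem}

A rationally convex set has arbitrarily small rationally convex compact neighborhoods: intersect a large polydisk with finitely many sets $\{|q|\ge1\}$, for polynomials $q$. So in (2) we may take the convergence to be uniform on a fixed neighborhood of $A$. By the Cauchy estimates, it then holds with all derivatives on a smaller fixed neighborhood.

The next lemma lets us move $M_0$ slightly without losing its symplectic properties.

\begin{lemma}\label{lem:move}
Every embedding $j\colon M_0\to\C^2$ that is sufficiently $C^\infty$-close to the inclusion extends to a diffeomorphism $\Phi$ of $\C^2$ such that $\phi=\phi_0\circ\Phi^{-1}$ is strictly plurisubharmonic and $j^*\lambda_\phi=\lambda_{\phi_0}|_{M_0}$.
\end{lemma}

\begin{proof}
The normal bundle of $M_0$ is $iTM_0$. On a fixed tubular neighborhood set
\[
\Phi(x+i\xi)=j(x)+i\,dj(\xi),\qquad x\in M_0,\quad \xi\in T_xM_0,
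\]
and interpolate to the identity with a fixed cutoff function. Then $\Phi$ is a compactly supported diffeomorphism close to the identity, so $\phi$ is strictly plurisubharmonic. At points of $M_0$ the derivative $d\Phi$ is complex linear, so $\Phi^*\lambda_\phi=\lambda_{\phi_0}$ there.
\end{proof}

\subsection{The branch curves}
Decompose $N_0$ into one $0$-handle and a nonempty collection of $1$-handles. Choose smooth functions $h\colon M_0\to\C$ and $g\colon M_0\to\R$ with the following properties.
\begin{itemize}
\item The function $h$ has no zeros on $N_0$, and its winding number along a loop in $N_0$ is odd exactly when the loop reverses orientation. This is possible because $N_0$ is homotopy equivalent to a wedge of circles.
\item The zero set of $g|_{N_0}$ is the union of the attaching arcs of the $1$-handles. Off these arcs, $g$ is positive on the $0$-handle and negative on the $1$-handles. Zero is a regular value of $g|_{N_0}$ and of $g|_{\partial N_0}$.
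\end{itemize}
Up to a small isotopy of the handle decomposition, these properties persist under $C^1$-small perturbations of $h$ and $g$.

\begin{lemma}\label{lem:poly}
After a small perturbation of $g$, there are an embedding $j$ as in Lemma \ref{lem:move} and polynomials $f_1,f_2,q_1,q_2$, with $q_1q_2\ne0$ on $j(M_0)$, such that the functions $r_k=f_k/q_k^2$ have the following properties.
\begin{enumerate}
\item On $N_0$, the function $r_1\circ j$ has no zeros, and its winding number is odd exactly on the orientation-reversing loops.
\item On $N_0$, the function $r_2\circ j$ has the same zeros as $g$, and equals $g$ near them.
\item The complex surface
\[
X=\{(z,u_1,u_2)\in\C^2\times\C^2 : u_1^2=f_1(z),\ u_2^2=f_2(z)\}
\]
is smooth.
\end{enumerate}
\end{lemma}

\begin{proof}
By Whitney's approximation theorem \cite{Wh}, there is an embedding $j_1$ arbitrarily close to the inclusion whose image $M_1$ is real analytic. By Lemma \ref{lem:move}, $M_1$ is Lagrangian for a K\"ahler form $d\lambda_\phi$. It is therefore totally real and, by Theorem \ref{thm:DS}(1), rationally convex. Perturb $h$ and $g$ so that they become real analytic when transported to $M_1$. They then extend to holomorphic functions $H$ and $G$ near $M_1$.

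By Theorem \ref{thm:DS}(2), approximate $H$ and $G$ on a fixed neighborhood of $M_1$ by $p_1/q_1$ and $p_2/q_2$. Set $f_k=p_kq_k+c_k$ with $c_k\in\C$. Sard's theorem, applied to $(z,u)\mapsto(u_1^2-p_1q_1,\,u_2^2-p_2q_2)$, shows that (3) holds for almost all $(c_1,c_2)$. Taking the $c_k$ small, we can make $r_1$ and $r_2$ as $C^\infty$-close as we like to $H$ and $G$ on a fixed neighborhood of $M_1$.

Along the arcs $g^{-1}(0)\cap N_0$ we have $dg\neq0$. So for $x$ in a fixed neighborhood of these arcs in $M_0$, we can choose $w(x)\in\C^2$ smoothly with $dG_{j_1(x)}(w(x))=1$. By the implicit function theorem, the equation
\[
r_2\big(j_1(x)+\zeta(x)w(x)\big)=g(x)
\]
has a solution $\zeta(x)\in\C$ that tends to $0$ in $C^\infty$ as $r_2\to G$. Multiply $\zeta$ by a fixed cutoff function equal to $1$ near the arcs, and put $j=j_1+\zeta w$. Then $r_2\circ j=g$ on a fixed neighborhood of the arcs. On the rest of $N_0$ the function $|g|$ is bounded away from zero, as is $|h|$ on all of $N_0$. So for a good enough approximation, (1) and (2) hold and Lemma \ref{lem:move} applies to $j$.
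\end{proof}

Fix this $j$, together with $\Phi$ and $\phi$ from Lemma \ref{lem:move}. Put $B=\{\phi\le1\}$ and $N=j(N_0)$. Use $\Phi$ to transport $g$, the loop $\ell$, and the coloring to $(B,N)$. The form $\lambda_\phi|_N$ is closed, and it vanishes where $\phi\ge\frac12$. The coloring has a section over $\{\frac12\le\phi\le1\}\setminus N$, since this set is the product of an unknot complement with an interval.

\subsection{Planar Lagrangians in the cover}
Let $\Pi\colon X\to\C^2$ be the projection $(z,u)\mapsto z$. The following proposition records all that we need about it.

\begin{proposition}\label{prop:cover}
There are a Stein domain $W=\{\psi\le b\}\subset X$, with $\psi$ strictly plurisubharmonic on $W$, and surfaces $P_+,P_-\subset W$ with the following properties.
\begin{enumerate}
\item Each component of $P_\pm$ is planar with nonempty boundary.
\item The surfaces $P_+$ and $P_-$ meet cleanly, along disjoint properly embedded arcs. These arcs can be oriented so that each boundary circle of $P_+$ or $P_-$ contains exactly one initial point and exactly one terminal point.
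\item The form $\lambda_\psi|_{P_\pm}$ is closed, and vanishes near $\partial W$. Thus $P_\pm$ is Lagrangian with Legendrian boundary.
\item There is a three-sheeted covering of $W\setminus(P_+\cup P_-)$ that sends meridians to transpositions and satisfies \emph{(C1)} and \emph{(C2)}. It has a section over $U\setminus(P_+\cup P_-)$ for some neighborhood $U$ of $P_+\cup P_-$.
\item The graph $\Gamma=\partial P_+\cup\partial P_-$ lies in the interior of a surface $\Sigma\subset\partial W$ on which the Reeb flow defines an embedding $\Sigma\times[-\tau,\tau]\subset\partial W$. For each boundary circle $\Lambda$ of $P_+$ or $P_-$, the loop $\Lambda\times\{\tau\}$ has trivial monodromy.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The surfaces.} Since $f_1=q_1^2r_1$, Lemma \ref{lem:poly}(1) shows that
\[
\widetilde N=\{(z,u_1): z\in N,\ u_1^2=f_1(z)\}
\]
is the orientation cover of $N$. Orient it. The subsurfaces $\widetilde N_\pm=\{\pm g\ge0\}$ are disjoint unions of polygons, whose sides alternate between arcs of $\{g=0\}$ and arcs of $\partial\widetilde N$. Orient the zero arcs as part of the boundary of $\widetilde N_+$; this is opposite to their orientation as part of the boundary of $\widetilde N_-$. In either case, each side of a polygon that lies in $\partial\widetilde N$ joins an initial point to a terminal point.

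Let $Q_\pm\subset X$ be the preimage of $\widetilde N_\pm$, so that $\Pi^{-1}(N)=Q_+\cup Q_-$. Near this set put $v=u_2/q_2$, so that $v^2=r_2$. Over each polygon this equation has two continuous solutions, which coincide exactly along the zero arcs. So each component of $Q_\pm$ is the double of a polygon along alternate sides, which is a planar surface. Each of its boundary circles is the double of a side lying in $\partial\widetilde N$.

Near a zero arc, choose coordinates $(y,g)$ on $\widetilde N$. There $r_2=g$, so $Q_+$ and $Q_-$ are smoothly parametrized by $(y,t)$ as
\[
Q_+=\{g=t^2,\ v=t\},\qquad Q_-=\{g=-t^2,\ v=it\}.
\]
Along $t=0$ their tangent planes meet only in the direction $\partial_y$, so the intersection is clean. Thus (1) and (2) hold for $Q_\pm$.

\smallskip
\emph{The Stein structure.} Choose $t_0>0$ so small that $r_2=g$ on $N\cap\{|r_2|\le t_0\}$. Let $\kappa\colon[0,\infty)\to[0,\infty)$ be smooth and nondecreasing, with $\kappa(t)=t$ near $0$ and $\kappa$ constant on $[t_0,\infty)$. Choose smooth positive functions $\chi_1,\chi_2$ on $\C^2$ such that, near $N$,
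\[
\chi_1=\frac1{|f_1|},\qquad \chi_2=\frac{\kappa(|r_2|)}{|r_2|\,|q_2|^2}.
\]
On $\C^2\times\C^2$ define
\[
\psi=\phi(z)+\epsilon\big(\chi_1(z)|u_1|^2+\chi_2(z)|u_2|^2\big).
\]
The Levi form of the first term is nonnegative, and vanishes only on vectors with $dz=0$. On such nonzero vectors the Levi form of the term in parentheses is positive. By compactness, $\psi$ is strictly plurisubharmonic near $\Pi^{-1}(B)$ for all small $\epsilon>0$.

Take $\epsilon$ small, let $b<1$ be a regular value of $\psi|_X$ close to $1$, and put
\[
W=X\cap\{\psi\le b\},\qquad P_\pm=Q_\pm\cap W.
\]
Then $W\subset\Pi^{-1}(B)$, and $\Pi^{-1}\{\phi\le\frac12\}$ lies in the interior of $W$. The restrictions of $\phi\circ\Pi$ to $Q_\pm$ and to the zero arcs have no critical points on the boundary. So $P_\pm$ is obtained from $Q_\pm$ by removing a thin collar, and (1) and (2) persist.

Near $\Pi^{-1}(N)$ we have $\psi=\phi\circ\Pi+\epsilon+\epsilon\kappa(|v|^2)$, and hence
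\[
\lambda_\psi=\Pi^*\lambda_\phi+2\epsilon\,\kappa'(|v|^2)\operatorname{Im}(\bar v\,dv).
\]
Wherever $\kappa'(|v|^2)\neq0$, the function $v$ is real on $P_+$ and imaginary on $P_-$. So the last term vanishes on $P_\pm$, and $\lambda_\psi|_{P_\pm}$ is the pullback of $\lambda_\phi|_N$. This proves (3).

\smallskip
\emph{The covering.} Pull back the coloring of $(B,N)$ by $\Pi$. Meridians have the right monodromy because $\Pi$ is a local diffeomorphism at points of $P_\pm$ off the zero arcs. The canonical section pulls back to a section near $P_+\cup P_-$. Condition (C1) holds because $\Pi(\partial W)\subset\{\frac12\le\phi\le1\}$. For (C2), perturb $\ell$ off the curve $\{f_1f_2=0\}$. Then $\ell^2$ lifts to a closed loop in $W$, whose monodromy again has order three. This proves (4).

\smallskip
\emph{The Reeb pushoffs.} At each vertex of $\Gamma$, two smooth Legendrian strands cross with distinct tangent lines, which span the contact plane. Hence $\Gamma$ lies in a surface $\Sigma$ transverse to the Reeb field, made of a disk at each vertex and a band along each edge. For small $\tau$ the Reeb flow embeds $\Sigma\times[-\tau,\tau]$.

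The holomorphic involution $\sigma\colon u_2\mapsto-u_2$ preserves $\psi$, so it commutes with the Reeb flow. It acts as a reflection on each boundary circle $\Lambda$, and therefore also on $\Lambda\times\{\tau\}$. Since $\Pi\circ\sigma=\Pi$, the image of $\Lambda\times\{\tau\}$ in $B\setminus N$ runs along a path and then retraces it. Its monodromy is trivial, which proves (5).
\end{proof}

\section{Proof of Theorem \ref{thm:counter}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Start with $W$ and $P_\pm$ from Proposition \ref{prop:cover}. We turn $P_+\cup P_-$ into an embedded Lagrangian disk, carrying the covering along.

\smallskip
\textbf{Step 1: Separating $P_+$ from $P_-$.} Each arc $a$ of the clean intersection has a tubular neighborhood $V_a\cong[0,1]\times D^3$ in which $P_+$ and $P_-$ are the products of $[0,1]$ with the first and second coordinate axes. Take these neighborhoods disjoint, contained in $U$, and so thin that they miss $\Sigma\times\{\tau\}$ and the loop in (C2). Write $F_a=[0,1]\times S^2\subset\partial V_a$.

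Pass to the completion of $W$, where $\lambda_\psi=e^s\alpha$ near and beyond $\partial W=\{s=0\}$. By Proposition \ref{prop:cover}(3), the surfaces $P_\pm$ are cylindrical near $\partial W$, and so are the arcs. Extend them cylindrically. Choose $k\colon\partial W\to\R$ supported very near the vertices of $\Gamma$, equal to $-1$ near initial points and to $+1$ near terminal points. Along each oriented arc, $e^sk$ is negative and increasing near the start, and positive and increasing near the end. So $e^sk$ extends inward to a function $K$ with
\[
dK(\dot a)>0\quad\text{along every arc } a,
\]
whose support in $W$ lies in $\bigcup_a (V_a\setminus F_a)$. Let $X_K$ be its Hamiltonian field, with the sign convention that $e^s$ generates the Reeb flow. Flow $P_-$ along $X_K$ for a small time $\delta>0$, and intersect with $W$. The result $P_-'$ is Lagrangian, and is cylindrical near $\partial W$.

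We claim that $P_-'\cap P_+=\emptyset$. It suffices to check this near an arc $a$. Along $a$, the hyperplane $TP_++TP_-$ is the symplectic orthogonal of $Ta$. Since $dK(\dot a)\ne0$, the field $X_K$ is transverse to this hyperplane. So the third coordinate of $D^3$, which vanishes on both $P_+$ and $P_-$, has nonzero derivative along $X_K$ near $a$. It is therefore nonzero on $P'_-$ near $a$, which proves the claim.

Put $P=P_+\sqcup P_-'$. Keep the covering outside the $V_a$, and use the standard coloring of $(V_a,P\cap V_a)$ inside. These glue along $F_a$ by Lemma \ref{lem:glue}, because $V_a\subset U$. Condition (C2) is unaffected. The old section over the boundary agrees with the new trivial sheets along the four-punctured spheres $\partial F_a\setminus P$, since these contain meridians. So (C1) holds as well, and $(W,P)$ has an essential coloring.

\smallskip
\textbf{Step 2: The surgery longitudes have trivial monodromy.} For small $\delta$, the link $\partial P$ lies in $\Sigma\times(-\tau,\tau)$, and its projection to $\Sigma$ has one crossing for each vertex of $\Gamma$ and no others. By the choice of $k$, the strand of $\partial P_-'$ passes over $\partial P_+$ at terminal points and under it at initial points. By Proposition \ref{prop:cover}(2), each component $\Lambda$ of $\partial P$ is therefore the lower strand at exactly one crossing.

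It follows that the vertical annulus from $\Lambda$ up to $\Sigma\times\{\tau\}$ meets the rest of the link exactly once, transversely. The covering over $\Sigma\times\{\tau\}$ was not changed in Step 1. So the top of this annulus has trivial monodromy, by Proposition \ref{prop:cover}(5). The sign of the monodromy is a homomorphism on first homology, and meridians are odd. Hence the contact longitude of $\Lambda$, which lies at the bottom of the annulus, is odd. The longitude of framing $\tb-1$ differs from it by a meridian, so it is even. It also fixes a sheet, by (C1). Its monodromy is therefore trivial.

\smallskip
\textbf{Step 3: Capping off.} Make $\psi$ Morse by a small perturbation supported in the interior of $W$. Moser's isotopy, which is also supported in the interior, carries $P$ to a Lagrangian for the new form. Discard the components of $W$ that do not contain the loop in (C2). Now $W$ is a connected Weinstein domain. What remains of $P$ is nonempty, by Lemma \ref{lem:obstruction} applied with $S=\emptyset$.

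For each component of $P$, attach Weinstein $2$-handles \cite{We} along all but one of its boundary circles, and add the cores to $P$. The cores join $P$ smoothly, because both are tangent to the Liouville field near the attaching circles. Since its components were planar, $P$ becomes a disjoint union of Lagrangian disks with Legendrian boundary.

Each handle $D^2\times D^2$ is attached with framing $\tb-1$. By Step 2, the monodromy over $S^1\times(D^2\setminus0)$ is trivial along the first factor, and it is a transposition along the second. So the covering extends over the handle as the standard coloring of $(D^2\times D^2,D^2\times0)$. The trivial sheet agrees with the old boundary section along $S^1\times S^1$, since this torus contains a meridian. Thus the coloring is still essential.

\smallskip
\textbf{Step 4: Joining the disks.} We use the coupled handles of \cite{EGL}. The model Weinstein $1$-handle has Liouville field
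\[
2x_1\partial_{x_1}-y_1\partial_{y_1}+\tfrac12(x_2\partial_{x_2}+y_2\partial_{y_2}).
\]
It contains the invariant Lagrangian band $\{x_1=y_2=0\}$, which meets each foot $\{y_1=\pm1\}$ in a Legendrian arc. All germs of Legendrian arcs are equivalent, so the handle can be attached in such a way that the band joins the boundaries of any two given disks. If $P$ has $n$ components, join them in a chain with $n-1$ such handles. We obtain a connected Weinstein domain, still called $W$, and a single Lagrangian disk $L$ with Legendrian boundary.

By Lemma \ref{lem:glue}, applied at each foot, the covering extends over each $1$-handle as the standard coloring. As before, the trivial sheet extends the boundary section. So $(W,L)$ has an essential coloring.

\smallskip
By (C1), the image of $\pi_1(\partial W\setminus\partial L)$ fixes a sheet. By (C2), the group $\pi_1(W\setminus L)$ does not. This proves the first assertion of the theorem. The others follow from Lemma \ref{lem:obstruction}, since the Liouville field is tangent to every cocore.
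\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:variants}]
(1) The longitude of $\partial L$ given by a parallel disk has trivial monodromy. The normal bundle of $L$ is isomorphic to its tangent bundle, so the contact framing is $-1$ relative to this longitude. Hence the longitude of framing $\tb-1$ differs from it by two meridians, and also has trivial monodromy. Attach a Weinstein handle along $\partial L$, as in Step 3. We obtain a Lagrangian sphere with an essential coloring, and Lemma \ref{lem:obstruction} applies.

(2) By \cite{El,CGHS}, $L$ is smoothly isotopic to a symplectic disk with transverse boundary, so it suffices to consider the exterior of $L$. The section in (C1) and the canonical section agree where both are defined. Together they give a section over the whole boundary of $W\setminus\nu(L)$. Thus $(W\setminus\nu(L),\emptyset)$ has an essential coloring. By Lemma \ref{lem:obstruction}, the exterior has no Weinstein structure, and hence no Stein structure.
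\end{proof}

\section{Lagrangian disks in the four-ball}\label{sec:ball}

\subsection{Proof of Theorem \ref{thm:ball}}
We use four known results.
\begin{enumerate}
\item[(F1)] \cite{El,CGHS} A Lagrangian disk in $B^4$ with Legendrian boundary $\Lambda$ is smoothly isotopic to a symplectic disk bounded by a positive transverse pushoff of $\Lambda$.

\item[(F2)] \cite{BO,Ru} Let $S\subset B^4$ be a symplectic surface with positively transverse boundary. There is a polynomial $f$, with $0$ a regular value of $f|_{B^4}$ and of $f|_{S^3}$, such that $C=B^4\cap f^{-1}(0)$ satisfies $(B^4,C)\cong(B^4,S)$ and $\partial C$ is transversely isotopic to $\partial S$.

\item[(F3)] \cite{Ka,Ho} Consider a solid torus with a given characteristic foliation on its boundary, which is convex with two longitudinal dividing curves. It has a unique tight contact structure, up to isotopy relative to the boundary. This is a standard neighborhood of a Legendrian core, unique up to Legendrian isotopy, whose contact framing is given by the dividing curves.

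\item[(F4)] \cite[\S16.2]{CE} Every Weinstein filling of $(S^3,\xi_{\st})$ is deformation equivalent to the standard ball.
\end{enumerate}
The last clause of (F2) comes from the way the two cited theorems are proved, and is also used in \cite{MT}. Boileau and Orevkov transversely isotope $\partial S$ to a closed braid, and identify $S$ with a positively braided surface bounded by that braid. Rudolph realizes this braided surface by an algebraic curve over the unit disk. After the fiber coordinate is shrunk, the curve meets $S^3$ in the transverse closure of the same braid.

\begin{proof}[Proof of Theorem \ref{thm:ball}]
By (F1) and (F2), there is a complex disk $C=B^4\cap f^{-1}(0)$ with $(B^4,C)\cong(B^4,L)$, whose boundary is transversely isotopic to a pushoff of $\Lambda$. After moving $\Lambda$ by a contact isotopy of $S^3$, we may assume that $\partial C$ is a smooth core of a standard neighborhood $R$ of $\Lambda$. Let $m$ and $l$ be the meridian and Seifert longitude on $\partial R$. Since $\Lambda$ bounds a Lagrangian disk, $\tb(\Lambda)=-1$. So the two dividing curves on $\partial R$ have class $l-m$.

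The function $|z|^2+\epsilon|f|^{-2}$ is strictly plurisubharmonic and exhausting on $\C^2\setminus f^{-1}(0)$. Consider its sublevel set
\[
W_\epsilon=\{|z|^2+\epsilon|f|^{-2}\le1\}=\{(1-|z|^2)\,|f|^2\ge\epsilon\}.
\]
The oriented real blowup of $B^4$ along $C$ is a manifold with corners, and its two faces have defining functions $1-|z|^2$ and $|f|$. For small $\epsilon>0$, the set $W_\epsilon$ is obtained by pushing in the boundary and rounding the corner. Thus $W_\epsilon$ is a Stein domain, and it is an exterior of $C$.

Away from $C$, the hypersurfaces $\partial W_\epsilon$ converge smoothly to $S^3$ as $\epsilon\to0$, and so do their complex tangencies. By Gray stability, for small $\epsilon$ there is a contact embedding of $(S^3\setminus\operatorname{int}R,\xi_{\st})$ in $\partial W_\epsilon$ that is close to the inclusion. The closure $R'$ of the complement of its image is a solid torus with meridian $l$, since $l$ bounds a parallel copy of $C$. The solid torus $R'$ is tight, because $\partial W_\epsilon$ is fillable, and each dividing curve meets $l$ once. By (F3), $R'$ is a standard neighborhood of a Legendrian knot $\Lambda'$. By definition, then, $\partial W_\epsilon$ is the contact $(+1)$-surgery on $\Lambda$. This proves the last assertion of the theorem.

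Let $W'$ be obtained from $W_\epsilon$ by attaching a Weinstein handle along $\Lambda'$. The pair $(m',l')=(l,-m)$ is a positively oriented meridian--longitude basis for $R'$. The contact framing of $\Lambda'$ is $l-m=l'+m'$, so the handle is attached with framing $l'=-m$. In other words, it is attached along a meridian of $C$, framed by the parallel meridians. This glues $\nu(C)$ back in. Therefore the cocore $L'$ of the handle satisfies
\[
(W',L')\cong(B^4,C)\cong(B^4,L).
\]
On the boundary, $R'$ is replaced by a standard neighborhood of $\partial L'$ with meridian $m$. By (F3), the pair $(\partial W',\partial L')$ is contactomorphic to $(S^3,\xi_{\st},\Lambda)$. By (F4), $W'$ is deformation equivalent to the standard ball. Pulling back its Weinstein structure by the diffeomorphism $(B^4,L)\cong(W',L')$ completes the proof.
\end{proof}

\subsection{Questions}
Theorems \ref{thm:counter} and \ref{thm:ball} leave open which Weinstein domains satisfy $(*)$. The proof for the ball depends on holomorphic foliations through (F2) and (F4), which suggests the following.

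\begin{question}
Does $(*)$ hold whenever the contact boundary of $W$ is planar?
\end{question}

Our counterexample is not explicit, because Theorem \ref{thm:DS} gives no bound on the degrees of the branch curves.

\begin{question}
Is there a non-regular Lagrangian disk in a Weinstein domain with a small, explicit handle diagram?
\end{question}

\end{document}
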